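# Tree Edit Distance in Õ(n + k⁴) Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that computes the unit-cost edit distance $k$ of two ordered labelled forests with $n$ nodes in $\tilde O(n+k^4)$ time. The best previous bounds in terms of $k$ were $O(n+k^6\log k)$ and $O(nk^2\log n)$. The algorithm extends the furthest-reaching-diagonal method from strings to trees. Its analysis rests on a tree version of the principle behind the greedy encodings of Kociumaka, Porat and Starikovskaya: two cheap alignments share a match unless the input is compressible.

## 1. Introduction

The tree edit distance $\mathrm{ted}(F,G)$ of two ordered labelled forests is the least number of node insertions, deletions and relabellings that turn $F$ into $G$. Let $n$ be the total number of nodes and $k$ the distance. The notation $\tilde O$ hides factors polylogarithmic in $n$.

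For strings, time $O(n+k^2)$ has been known since the 1980s [Mye86, LV88]. For trees, the general bound is $O(n^{2.686})$ [NPS+25], and the following bounds are known in terms of $k$.

| Time | Source |
|---|---|
| $O(nk^3)$ | Touzet [Tou05] |
| $O(nk^2\log n)$ | Akmal and Jin [AJ21] |
| $\tilde O(n+k^{15})$, randomized | Das, Gilbert, Hajiaghayi, Kociumaka, Saha and Saleh [DGH+22] |
| $O(n+k^7\log k)$ | Das, Gilbert, Hajiaghayi, Kociumaka and Saha [DGH+23] |
| $O(n+k^6\log k)$ | Kociumaka and Shahali [KS25] |

In October 2026, Hu, Kociumaka, Nogler and Saha [HKNS26] listed [AJ21] and [KS25] as the state of the art. We prove the following.

**Theorem.** *There is a deterministic word-RAM algorithm that computes $k=\mathrm{ted}(F,G)$ in $\tilde O(n+k^4)$ time.*

This is polynomially faster than all the bounds above for $n^{1/6+\varepsilon}\le k\le n^{1/2-\varepsilon}$. It extends the range of near-linear time from $k\le n^{1/6}$ to $k\le n^{1/4}$. At $k=n^{1/4}$, the previous bound was $\tilde O(n^{3/2})$.

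We do not show that the exponent 4 is optimal. The known conditional lower bound is only quadratic [BI18]. Unlike [KS25], we treat only unit costs.

**Approach.** The greedy encodings of Kociumaka, Porat and Starikovskaya [KPS21] rest on two facts about strings. First, greedy alignments branch only at mismatches, so one can jump from each mismatch to the next. Second, where cheap alignments do not share their matches, the string is piecewise periodic and hence compressible. Das et al. [DGH+22] used these ideas to shrink the input forests. We use them to speed up the dynamic program itself.

1. Along a path of $F$, we arrange the states into $O(k^2)$ diagonals on which the values are monotone. Greedy jumps compute the table in $\tilde O(k^3)$ time, given the distances for subtrees hanging off the path (Section 5). Only $\tilde O(k)$ paths need a table.
2. Distances for small subtrees are computed on demand. This costs $\tilde O(k)$ times the total growth of the table along its diagonals (Section 6).
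3. If a part of $F$ is compressible, its small subtrees can be handled in bulk. Otherwise any two cheap mappings share a match in it (Section 3). This limits the total growth that we pay for to $\tilde O(k^3)$ (Sections 7–9).

We also use the recurrences of Zhang and Shasha [ZS89] and Klein [Kle98], the banding of [KS25], and the idea of monotone diagonals [Ukk85, LV88]. Section 4 is inspired by tree inclusion [KM95] and by the parameter of Wu, Manber, Myers and Miller [WMMM90].

## 2. Preliminaries

From now on $k\ge1$ is a given threshold. We compute $\mathrm{ted}(F,G)$ if it is at most $k$, and reject otherwise. Doubling $k$ then proves the theorem. We reject at once if the sizes of $F$ and $G$ differ by more than $k$.

**Forests.** We write a forest as its string of labelled parentheses. Node $u$ opens at position $\ell(u)$ and closes at $r(u)$. Its subtree $T(u)$ has $|u|$ nodes. We say that $u$ is *to the left of* $u'$ if $r(u)<\ell(u')$.

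The *cut* $G[I]$ of an interval $I$ is the set of nodes with both parentheses in $I$, and likewise in $F$. A *range* is a union of subtrees of consecutive siblings.

Using suffix arrays, we can compare substrings in $\tilde O(1)$ time after near-linear preprocessing. In particular, we give subtrees integer identifiers that agree exactly for identical subtrees.

**Mappings.** A *mapping* is a one-to-one set of node pairs that preserves the relative order of all parentheses. Its weight $\mathrm{wt}(\mu)$ counts 2 for each pair with equal labels and 1 for each other pair. The *cost* of $\mu\subseteq X\times Y$ on $(X,Y)$ is $|X|+|Y|-\mathrm{wt}(\mu)$. The minimum cost on $(F,G)$ is $\mathrm{ted}(F,G)$ [Tai79].

A mapping of cost at most $k$ on $(F,G)$ leaves at most $2k$ parentheses unmatched. Its pairs therefore satisfy
$$|\ell(u)-\ell(v)|\le 2k,\qquad |r(u)-r(v)|\le 2k. \tag{1}$$
Below, *pair* always means a pair $(u,v)\in F\times G$ satisfying (1), and mappings consist of such pairs.

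Let $d(X,Y)$ be the minimum cost on $(X,Y)$. Let $\rho(u,v)$ be the minimum cost on $(T(u),T(v))$ of a mapping containing $(u,v)$. We write $d_P$ and $\rho_P$ when only pairs from a set $P$ may be used. Adding or removing one node of $X$ or $Y$ changes $d_P(X,Y)$ by at most 1.

Put $\delta(u,v)=\big||u|-|v|\big|$. The *excess* of a pair is
$$\mathrm{ex}(u,v)=\rho(u,v)-\delta(u,v).$$
The *loss* of a mapping on a set of nodes counts 2 for each unmatched node and 1 for each relabelled node. For a mapping between $T(u)$ and $T(v)$, the cost equals $\delta(u,v)$ plus the loss on the smaller tree. The loss on the larger tree is no smaller.

**Lemma 1.** *If $\mu$ attains $\rho(u,v)$ and $(u',v')\in\mu$, then the restriction of $\mu$ to $T(u')$ attains $\rho(u',v')$, and $\mathrm{ex}(u',v')\le\mathrm{ex}(u,v)$.*

*Proof.* A better mapping for $(u',v')$ could be substituted into $\mu$. For the inequality, say $|u|\le|v|$. Then $\mathrm{ex}(u,v)$ is the loss on $T(u)$. This is at least the loss on $T(u')$, which is at least $\mathrm{ex}(u',v')$. ∎

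**Twigs.** Let $M=10k$. A node $u\in F$ is *big* if $|u|>M$, and *small* otherwise. A pair is big or small according to its $F$-node. A *twig* is a maximal subtree with a small root.

Adding equally labelled roots above both forests preserves the distance. Indeed, at most one pair of a mapping uses a new root, so removing both roots does not increase the cost. By doing this $M+1$ times at the outset, we may assume that $F$ is a tree with a big root.

**The optimal mapping.** For the analysis, assume $\mathrm{ted}(F,G)\le k$ and fix an optimal mapping $\mathcal O$. For a cut $X$ of $F$, let $\mathrm{hull}(X)$ be the smallest interval containing the parentheses of the $\mathcal O$-partners of $X$.

**Lemma 2.** *Let $X$ be a cut, let $Y=G[\mathrm{hull}(X)]$, and let $q$ be the cost of $\mathcal O$ restricted to $(X,Y)$. Suppose that $s$ matched nodes outside $X$ have a parenthesis in the interval spanned by $X$. Then $q\le k$ and $d(X,Y)\ge q-2s$.*

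*Proof.* $\mathcal O$ matches $X$ only into $Y$ and $Y$ only into $X$, so $q\le k$. Delete the $s$ pairs in question. The remaining pairs outside $X$ have their parentheses outside the span of $X$ and outside $\mathrm{hull}(X)$, on corresponding sides. So they can be combined with any mapping between $X$ and $Y$. The result is no cheaper than $\mathcal O$. ∎

For a range $H$, let $c(H)$ count the nodes of $H$ that $\mathcal O$ deletes or relabels, plus the unmatched nodes of $G$ with a parenthesis in $\mathrm{hull}(H)$. Every other node with a parenthesis in $\mathrm{hull}(H)$ is matched into $H$. We have $c(H)\le k$. Disjoint ranges have disjoint hulls, so
$$\sum_H c(H)\le 2k\quad\text{for every family of disjoint ranges.} \tag{2}$$

## 3. A common match, or few distinct twigs

The *key* of a twig $T(u)$ consists of its own string and the substring of $G$ at positions $[\ell(u)-2k,\,r(u)+2k]$, padded with blanks if necessary. The key determines all pairs with $F$-node in the twig, and their values $\rho$, up to translation.

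For $X\subseteq F$, let $\kappa(X)$ be the total size of the twigs in $X$, counting one twig per key. This function is monotone and subadditive.

A twig is an *anchor* of two mappings if both map it isomorphically onto the same subtree of $G$. The next lemma is our form of the compressibility lemma of [KPS21].

**Lemma 3.** *There is $\kappa_0=\Theta(k^2)$, with $\kappa_0\ge2M$, such that the following holds. Let $H$ be a range with $\kappa(H)>\kappa_0$. Let $\mu_1,\mu_2$ be mappings that each match all but at most $k$ nodes of $H$ to equally labelled nodes. Then their anchors in $H$ have total size greater than $2M$.*

*Proof.* Keep only the equally labelled pairs. Each mapping gives an increasing map $\varphi$ on all but at most $2k$ positions of $H$. The offset $\varphi(p)-p$ stays in $[-2k,2k]$. It decreases only across unmapped positions, by at most $2k$ in total. Hence it increases at most $6k$ times.

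Apart from $O(k)$ positions, $H$ therefore splits into $O(k)$ intervals on each of which both maps are translations. Call a twig *deep* if it lies in such an interval $S$ at distance at least $2M+8k$ from both ends. The other twigs have total size $O(k^2)$.

Let $\tau$ be deep in $S$, and let $a_1\le a_2$ be the two offsets on $S$. If $a_1=a_2$, then $\tau$ is an anchor. Otherwise put $p=a_2-a_1\le4k$. For all $x\in S$, the symbol of $F$ at $x$ equals the symbols of $G$ at $x+a_1$ and $x+a_2$. So $F$ has period $p$ on $S$, and $G$ has period $p$ on $S+a_1$.

Shifting $\tau$ left by $p$ gives an identical subtree. It is a twig, because a small parent of it would shift back to a small parent of $\tau$. It has the same key as $\tau$. Repeating the shift, we reach a twig with this key that is not deep.

Thus $\kappa(H)$ is at most $O(k^2)$ plus the total size of the anchors. ∎

## 4. Pairs of small excess

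**Lemma 4.** *Let $X$ and $Z$ be cuts, one in each forest. Let $Q$ be a given set of pairs between them in which every node of $X$ occurs at most $w$ times, and let $E\ge1$. For $(x,v)\in Q$, let $\lambda(x,v)$ be the least loss on $T(x)$ of a $Q$-mapping between $T(x)$ and $T(v)$ that contains $(x,v)$. All values $\lambda(x,v)\le E$ can be found in time $\tilde O(|X|\,E\min\{|Z|,wE\})$.*

*Proof.* Decompose $X$ into heavy paths and process them bottom-up. For each path, dismantle the subtree of its top by repeatedly deleting a leftmost or rightmost root. Delete a path node only when it is the sole root. This produces $O(|X|\log|X|)$ forests $X'$ in total.

For $e\le E$, let $S(X',e)$ be the sorted list of inclusion-minimal intervals $I$ such that some $Q$-mapping from $X'$ into $Z[I]$ has loss at most $e$ on $X'$. The empty interval is allowed.

A nonempty minimal interval starts at the partner of the first matched node of $X'$. That node is among the first $E+1$ in preorder. Distinct minimal intervals have distinct left ends, so each list has length $O(\min\{|Z|,wE\})$.

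The value $\lambda(x,v)$ is the relabelling cost of $(x,v)$ plus the least $e$ for which $S(T(x)-x,e)$ has an interval strictly inside $v$.

Let $x$ be the next node deleted from $X'$, say its leftmost root. Then $S(X',e)$ consists of the minimal intervals among the following candidates:

- the intervals of $S(X'-x,e-2)$;
- for each $(x,v)\in Q$, the smallest interval containing $v$ and the first member of $S(X'\setminus T(x),\,e-\lambda(x,v))$ that is empty or lies to the right of $v$, if there is one.

Lists with a negative second argument are empty. The two cases correspond to $x$ being unmatched or matched. The rightmost case is symmetric. Binary search and sorting give the time bound. ∎

**Corollary 5.** *For a range $H$ and $E\ge1$, the small pairs in $H$ of excess at most $E$, with their values $\rho$, can be tabulated for $\tilde O(1)$-time lookup in time $\tilde O(|H|+\kappa(H)\,kE)$.*

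*Proof.* For one twig $\tau$ per key, apply Lemma 4 in both directions between $\tau$ and the $O(k)$ nodes of $G$ in its key, allowing all pairs. This takes $\tilde O(|\tau|kE)$ time. ∎

## 5. Greedy diagonals along a path

Fix a downward path $\pi$ of big nodes, from a node $t$ to a node with no big child. In this section we replace $G$ by its cut on $[\ell(t)-2k,\,r(t)+2k]$.

Fix also a set $P$ of allowed pairs. We require that $P$ contain every pair with $F$-node on $\pi$ and every pair with identical subtrees.

### 5.1 Types and charts

The children of the last node of $\pi$ are roots of twigs. The *core* is the shortest prefix of these twigs with at least $M$ nodes. It has fewer than $2M$ nodes. Let $h$ be the half-integer midpoint of its interval, and call $[h-2k,h+2k]$ the *middle*.

A node of $T(t)$ has type *left* if it closes before $h$, type *right* if it opens after $h$, and type *spine* otherwise. The types in $G$ are as follows.

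| | closes before $h+2k$ | closes after $h+2k$ |
|---|---|---|
| opens before $h-2k$ | left | spine |
| opens after $h-2k$ | central | right |

The core extends at least $10k$ positions to each side of $h$. Together with (1), this gives three facts.

- **(T1)** A spine node of $G$ pairs only with spine nodes of $F$.
- **(T2)** If $(u,v)$ is a pair and $u$ is outside the core, then $v$ has the type of $u$. If this type is left or right, then all of $T(v)$ has that type and is disjoint from the middle.
- **(T3)** If a mapping matches all but at most $k$ core nodes, then the interval spanned by their partners contains the middle.

For (T3), note that at least $3k$ core nodes open before $h-4k$, and at least $3k$ close after $h+4k$.

**The chain.** Dismantle $T(t)$ one node at a time. If the remaining forest is a single tree with a spine root, delete that root. Otherwise delete the rightmost root if it is a right node, and the leftmost root if not. In reverse order, this gives cuts
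$$\emptyset=X_0\subset X_1\subset\dots\subset X_N=T(t),\qquad X_i=X_{i-1}+x_i.$$
The core is $X_{i_0}$ for some $i_0$. Within $X_i$, a left node $x_i$ is first in preorder, a right node $x_i$ is last in postorder, and a spine node $x_i$ is both. If $x_i$ is not a spine node, then $X_i\setminus T(x_i)=X_{i-|x_i|}$.

**Charts.** A *chart* groups the types into two classes. We use two charts, which are mirror images.

- In chart R, class 1 consists of the left nodes, and class 2 of the spine and right nodes.
- In chart L, class 1 consists of the left and spine nodes, and class 2 of the right nodes.

List class 1 of $G$ by decreasing opening position and class 2 by increasing closing position. The *chart set* $Y(z_1,z_2)$ consists of the central nodes and the first $z_j$ nodes of each class $j$. The last of these $z_j$ nodes is the *outermost* node of its class.

Every cut $G[\alpha,\beta]$ whose interval contains the middle is a chart set. It belongs to chart R if every spine node closing by $\beta$ opens at or after $\alpha$. Otherwise it belongs to chart L, because the spine nodes are nested.

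A node of $Y$ is *incomplete* if one of its descendants is missing from $Y$. In a set of chart R, the incomplete nodes are exactly the spine nodes that open before the first omitted node of class 1. They precede all other nodes of $Y$ in preorder. Deleting them leaves a cut, which we call $Y^\circ$. The mirror statements hold in chart L.

### 5.2 The recurrence

Let $Y$ be a nonempty cut or chart set, let $i\ge1$, and put $x=x_i$.

**Case A.** *Either $x$ is a left node and $Y$ is a set of chart R with incomplete nodes, or the mirror situation holds.* By (T1), $x$ cannot be matched to an incomplete node. So if $x$ is matched, preservation of order forces all incomplete nodes to be unmatched. Hence
$$d_P(X_i,Y)=\min\{1+d_P(X_{i-1},Y),\ |Y\setminus Y^\circ|+d_P(X_i,Y^\circ)\}.$$

**Case B.** *Otherwise.* If $x$ is left, let $y$ be the first node of $Y$ in preorder. If $x$ is right, let $y$ be the last in postorder. If $x$ is a spine node, take the last in postorder when $Y$ belongs to chart R, and the first in preorder otherwise.

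If $x$ and $y$ are both matched, they are matched to each other. So $d_P(X_i,Y)$ is the minimum of the two *deletion terms*
$$1+d_P(X_{i-1},Y),\qquad 1+d_P(X_i,Y-y),$$
and, if $(x,y)\in P$, one of the following *match terms*:
$$\rho_P(x,y)+d_P(X_{i-|x|},\,Y\setminus T(y))\quad\text{if $x$ is not a spine node}, \tag{3}$$
$$[\text{labels differ}]+|Y\setminus T(y)|+d_P(X_{i-1},\,(Y\cap T(y))-y)\quad\text{if it is}. \tag{4}$$
In (3), $y$ is not a spine node by (T1), so $T(y)\subseteq Y$.

All sets on the right-hand sides are again cuts or chart sets. This is clear if $Y$ is a cut, and in Case A. In Case B with incomplete nodes, say in chart R, the node $y$ is outermost in class 2. Either it is a spine node with $Y\subseteq T(y)$, or it lies to the right of a spine node and $T(y)$ is a final segment of class 2 in $Y$. The claim follows in both cases.

### 5.3 Monotonicity and greedy steps

Fix a chart. Let $f(i)\in\mathbb Z^2$ count the nodes of the two classes in $X_i$. A *cell* $(i,\sigma)$ has a *time* $i\ge i_0$ and a *diagonal* $\sigma\in\mathbb Z^2$.

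Put $z=f(i)+\sigma$. Obtain $\bar z$ by clamping each $z_j$ between 0 and the size of class $j$ in $G$. The cell is *real* if $z=\bar z$. With $\|\cdot\|$ denoting the $\ell_1$ norm, define
$$D(i,\sigma)=\min\{k+1,\ d_P(X_i,Y(\bar z))+\|z-\bar z\|\}.$$
The *table* of $\pi$ consists of these values in both charts.

**Lemma 6.**

1. $|D(i,\sigma)-D(i,\sigma')|\le\|\sigma-\sigma'\|$.
2. $D(i-1,\sigma)\le D(i,\sigma)$ *for* $i>i_0$.
3. *If $D(i,\sigma)\le k$, then $|\sigma_1|,|\sigma_2|\le k+2M$.*

*Proof.* (1) A unit change of $\sigma$ changes either $Y(\bar z)$ by one node or the penalty $\|z-\bar z\|$ by one.

(2) Let $j$ be the class of $x_i$. By (T2), $x_i$ can be matched only within class $j$.

Suppose that $z_j$ is the index of a node $y$ of class $j$. Passing to time $i-1$ removes $x_i$ and $y$. In the order defining the class, $x_i$ is extreme in $X_i$ and $y$ is extreme among the possible partners of $x_i$. So if $x_i$ is matched to a node other than $y$, then $y$ is unmatched. Thus at most one pair of a mapping involves $x_i$ or $y$. Removing both nodes lowers $|X|+|Y|$ by 2 and the weight by at most 2.

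If $z_j$ exceeds the size of the class, the penalty falls by 1 and $d_P$ rises by at most 1. If $z_j\le0$, then $x_i$ cannot be matched, so $d_P$ falls by 1 and the penalty rises by 1.

(3) Nodes outside the core are matched within their class, and the core has fewer than $2M$ nodes. ∎

Consider a real cell $(i,\sigma)$ with $i>i_0$ and set $Y$. It is *free* if $x=x_i$ forms a pair with a node $y\in Y$ such that one of the following holds:

- $x$ is left, $y$ is first in preorder, and their subtrees are identical;
- $x$ is right, $y$ is last in postorder, and their subtrees are identical;
- $x$ is a spine node, $y$ is both first and last, and their labels agree.

**Lemma 7.** *If $(i,\sigma)$ is free, then $D(i,\sigma)=D(i-1,\sigma)$. After $\tilde O(|t|)$ preprocessing, given a real cell $(i,\sigma)$, we can find the largest $i'\le i$ with $(i',\sigma)$ not free in $\tilde O(1)$ time.*

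*Proof.* By (T2), $y$ is outermost in the class of $x$, so the cell $(i-1,\sigma)$ has set $Y-y$. If $x$ is a spine node, matching $x$ to $y$ gives $D(i,\sigma)\le D(i-1,\sigma)$. Otherwise, matching the whole subtrees gives
$$D(i,\sigma)\le D(i-|x|,\sigma)\le D(i-1,\sigma).$$
Monotonicity gives equality.

For the second claim, by binary search it suffices to test whether all cells at times $i,i-1,\dots,i'+1$ are free.

The *left word* of a set lists its left and spine nodes in preorder. It writes a left node as its subtree identifier and a spine node as its label, over disjoint alphabets. The *right word* lists the right and spine nodes in reverse postorder in the same way.

Suppose that $X_i\setminus X_{i'}$ has $p$ left or spine nodes and $q$ right or spine nodes. Each free step removes the first letter of the relevant words. By induction, all the cells are free exactly when:

1. the left words of $X_i$ and $Y$ agree on their first $p$ letters, and the right words agree on their first $q$ letters; and
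2. the corresponding nodes satisfy (1).

The words of $X_i$ are suffixes of those of $X_N$. Each word of $Y$ consists of a substring of the list of $G$-nodes of a single type, followed by a suffix of the corresponding word of $G$. So the first condition takes $O(1)$ substring comparisons.

For the second condition, number the nodes of each type from the inside out, in the orders used for the classes. Within each type, corresponding nodes differ by a fixed index shift. Given the first condition, we need only check opening positions for left nodes, closing positions for right nodes, and both for spine nodes. For each $F$-node, the shifts that pass this check form an interval, which we precompute. Range-minimum and range-maximum queries on the endpoints complete the test. ∎

### 5.4 Computing the table

An *oracle* for $P$ decides whether a pair with a spine $F$-node is in $P$. For a pair $(x,y)$ with $x$ not a spine node, and for $b\le k$, it decides whether $(x,y)\in P$ and $\rho_P(x,y)\le b$.

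**Proposition 8.** *After $\tilde O(|t|)$ preprocessing independent of $P$, the table up to any time $i_1\ge i_0$ can be computed with $\tilde O(k^3)$ operations and oracle calls. The calls concern only nodes of $X_{i_1}$. Afterwards, any entry can be read in $\tilde O(1)$ time.*

*Proof.* Core nodes pair only with nodes of the cut $G'$ obtained by widening the core's interval by $2k$ on each side. A chart set intersected with $G'$ is a chart set of $G'$. As $|G'|=O(k)$, the forest $G'$ has $O(k^2)$ cuts and chart sets. We tabulate the recurrence on these sets for $i\le i_0$, with values capped at $k+1$. This gives all entries at time $i_0$ within the bound.

Now take $e=0,1,\dots,k$ in turn. For each chart and each of the $O(k^2)$ diagonals in Lemma 6(3), find by binary search the last time $i\le i_1$ with $D(i,\sigma)\le e$. These times represent the table. During round $e$, all values below $e$ are already known.

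We test $D(i,\sigma)\le e$ as follows.

1. If the value is below $e$, answer yes. If the cell is not real, its penalty is positive, so the known values decide the test.
2. Skip the free cells using Lemma 7. If this reaches time $i_0$, look up the answer.
3. Apply the recurrence. Since the cell is not free, each term is a positive quantity plus a value of $d_P$. This value matters only if it is below $e$, and then it is known. Here a cut whose interval does not contain the middle has value greater than $k$, by (T3).
4. Examine the term (3) last, and only if both deletion terms exceed $e$. If its $d_P$-value is some $e'<e$, call the oracle with $b=e-e'$.

Sizes, extreme nodes and chart coordinates are found by binary search in the lists of nodes of each type. So each of the $\tilde O(k^3)$ tests takes $\tilde O(1)$ operations. ∎

## 6. Paying for oracle calls

Fix $\pi$, a chart, and a twig $\tau\subseteq T(t)$ outside the core. Its nodes lie in a single class $j$, and $\tau=X_{i^+}\setminus X_{i^-}$ for some times $i^-<i^+$.

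For a pair $(u,v)$ with $u=x_i\in\tau$, let $\mathrm{off}(u,v)$ be the index of $v$ in class $j$ minus $f_j(i)$. This equals $\sigma_j$ for any real cell $(i,\sigma)$ in which $v$ is outermost.

A *job* for $\tau$ is given by powers of two $E\le L\le2(k+1)$ and an interval $J=[(m-1)L,(m+2)L]$ with $m\in\mathbb Z$. It *covers* a pair $(u,v)$ with $u\in\tau$ if
$$\mathrm{ex}(u,v)\le E\quad\text{and}\quad[\mathrm{off}(u,v)-\rho(u,v),\ \mathrm{off}(u,v)+\rho(u,v)]\subseteq J.$$

**Lemma 9.** *If a job covers $(u,v)$, it covers every pair of every mapping attaining $\rho(u,v)$. The covered pairs and their values can be computed in $\tilde O(kLE^2)$ time.*

*Proof.* Say $\tau$ is of left type, and let $(u',v')$ belong to such a mapping. The nodes of $T(u)$ before $u'$ in preorder are matched only with the nodes of $T(v)$ before $v'$, and conversely. The sizes of these two sets differ by $|\mathrm{off}(u',v')-\mathrm{off}(u,v)|$. This difference is therefore at most $\rho(u,v)-\rho(u',v')$. With Lemma 1, the first claim follows.

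Let $Q$ be the set of pairs with $F$-node in $\tau$ and offset in $J$. Every node occurs in $O(L)$ of them. Apply Lemma 4 in both directions. We always have $\rho_Q\ge\rho$, with equality on covered pairs. So a pair is covered exactly when the two conditions hold with $\rho_Q$ in place of $\rho$. ∎

Consider the question "is $\rho(u,v)\le b$?" and write $\delta=\delta(u,v)$. If $b<\delta$, the answer is no. Otherwise define $\mathrm{job}(u,v,b)$ by taking the least powers of two $L\ge b+1$ and $E\ge b-\delta+1$, with $m=\lfloor\mathrm{off}(u,v)/L\rfloor$. This job covers $(u,v)$ whenever $\rho(u,v)\le b$, so it answers the question.

The *growth* of diagonal $\sigma$ during $\tau$ is $\Delta_\tau(\sigma)=D(i^+,\sigma)-D(i^-,\sigma)\ge0$. A job is *funded* by the table if
$$\sum_{\sigma:\ \sigma_j\in J}\Delta_\tau(\sigma)\ \ge\ 2^{-17}LE^2.$$
Each $\Delta_\tau(\sigma)$ appears in $\tilde O(1)$ such sums. By Lemma 9,
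$$\text{all funded jobs for $\tau$ together take time }\ \tilde O(k)\cdot\sum_\sigma\Delta_\tau(\sigma). \tag{5}$$

**Lemma 10.** *Let $\delta\le b\le k$ and $g=(b-\delta+1)/4$. Let $(i',\sigma')$ and $(i'',\sigma'')$ be cells with times in $[i^-,i^+]$ such that:*

- *the diagonals agree outside coordinate $j$, and $\|\sigma'-\sigma''\|\ge\delta-1$;*
- *both $\sigma'_j$ and $\sigma''_j$ are within $\delta$ of $\mathrm{off}(u,v)$;*
- $D(i',\sigma')-D(i'',\sigma'')\ge\|\sigma'-\sigma''\|+g$.

*Then $\mathrm{job}(u,v,b)$ is funded.*

*Proof.* By Lemma 6, every diagonal $\sigma$ satisfies
$$\Delta_\tau(\sigma)\ge D(i',\sigma')-D(i'',\sigma'')-\|\sigma-\sigma'\|-\|\sigma-\sigma''\|.$$
So the growth is at least $g$ on the segment from $\sigma'$ to $\sigma''$. It is at least $g/2$ on the rectangle obtained by widening this segment by $\lfloor g/8\rfloor$ in all four directions.

The rectangle has at least $\max\{\delta,g/8\}\ge(b+1)/33$ values of coordinate $j$, all in $J$. It has at least $g/8$ values of the other coordinate. Its total growth is thus at least $(b+1)g^2/528$. This exceeds $2^{-17}LE^2$, since $L<2(b+1)$ and $E<8g$. ∎

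**Corollary 11.** *If Proposition 8 calls the oracle on $(x,y,b)$ with $x\in\tau$ and $b\ge\delta(x,y)$, then $\mathrm{job}(x,y,b)$ is funded in the chart of the tested cell.*

*Proof.* The call is made in some round $e$, at a cell $(i,\sigma)$ with $\sigma_j=\mathrm{off}(x,y)$. This cell and the cells of both deletion terms have values at least $e$. Their $j$-coordinates are $\sigma_j$ and $\sigma_j\pm1$. The cell in (3) has value $e-b$ and $j$-coordinate $\sigma_j+|x|-|y|$. By (T2), all four cells lie in the same chart and share the other coordinate.

Take the cell in (3) as $(i'',\sigma'')$. If $\delta=0$, take the current cell as $(i',\sigma')$; the values differ by at least $b\ge g$, since $b\ge1$. If $\delta\ge1$, take the deletion cell at distance $\delta-1$; the values differ by at least $b=(\delta-1)+4g$. Lemma 10 applies in both cases. ∎

## 7. The algorithm

### 7.1 Paths and regions

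Call $u\in F$ *rich* if $\kappa(T(u))>\kappa_0$, and *poor* otherwise. Rich nodes are big, and their ancestors are rich.

Partition the big nodes into downward paths. A node with a rich child continues to its largest rich child. Any other node with a big child continues to its largest child. A path is rich or poor according to its top.

When a root-to-leaf walk enters a new path, either the subtree size halves or the walk passes from rich to poor. So every node lies below $O(\log n)$ path tops. There are $O(n/k)$ paths, because their last nodes have disjoint big subtrees.

A path is *clean* if its top forms a pair with a node having an identical subtree. Otherwise it is *dirty*. Paths below a clean path are clean. The top $t$ of a dirty path has $c(T(t))\ge1$. Applying (2) to each of the $O(\log n)$ levels of paths gives
$$\#\{\text{dirty paths}\}\ \le\sum_{\text{path tops }t}c(T(t))=O(k\log n). \tag{6}$$

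If $u$ lies on a clean path, then every pair $(u,v)$ satisfies
$$\rho(u,v)=\delta(u,v)+[\text{labels differ}]. \tag{7}$$
To see this, let $u'$ be the identical copy paired with $u$. Since $u$ is big, (1) implies that $u'$ and $v$ overlap, so they are nested. Match $u$ to $v$, and match the proper descendants of the lower of $u',v$ to their originals. This attains the evident lower bound. Apart from $(u,v)$, it uses only pairs with identical subtrees.

If the root of $F$ is poor, we finish at once. Apply Corollary 5 with $E=k$, and allow the resulting pairs and all big pairs. This includes all of $\mathcal O$. Compute the tables of the dirty paths bottom-up, with the oracle of Section 7.2. By (6), the total time is $\tilde O(n+k^4)$. From now on, assume that the root is rich.

Each rich dirty path $\pi$ has the following *regions*.

- Its *base* $W=X_{i_W}$ is the first set in its chain that is a range with $\kappa(W)>\kappa_0$.
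- Its *branches* are the subtrees $T(u)$ disjoint from $W$ such that $u$ is the top of a poor dirty path and the parent of $u$ lies on $\pi$.

The lowest rich node of $\pi$ has only poor children. The base is a range of these children, and it contains the core. It arises by adding one poor subtree to a range with $\kappa\le\kappa_0$. So every region has $\kappa\le2\kappa_0$.

Regions are unions of maximal poor subtrees. They are pairwise disjoint, and every poor dirty path lies in one of them.

All of this structure is computed in $\tilde O(n)$ time. We sort the keys, compute $\kappa$ by merging smaller key sets into larger ones, and try $O(k)$ candidate copies for each path top.

### 7.2 Allowed pairs and the oracle

The algorithm builds a single set $P$ of allowed pairs. It contains all big pairs and all pairs whose $F$-node is outside the regions.

Within a region $H$, let $P_\theta$ consist of the big pairs and the small pairs of excess at most $8\theta$. The part of $P$ in $H$ will be $P_{\theta_H}$ for some $\theta_H\ge1$. In a branch, we also add the pairs covered by certain jobs. By Lemmas 1 and 9, $\rho_P=\rho$ on all small pairs of $P$.

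The oracle handles a pair $(u,v)$ as follows.

- If $u$ is small and lies in a region, look up the tabulated pairs and the $\tilde O(1)$ jobs that could cover $(u,v)$. This case includes the cores of all dirty paths.
- If $u$ is any other small node, use $\mathrm{job}(u,v,b)$. Results are stored, so no job is executed twice for the same path and chart.
- If $u$ lies on a clean path, use (7).
- If $u$ lies on a lower dirty path, read $d_P(T(u)-u,\,T(v)-v)$ from its table and add the relabelling cost.

### 7.3 The main procedure

Process the rich dirty paths $\pi$ bottom-up, in three steps.

**Step 1: choose thresholds.** For each region $H$ of $\pi$, try $\theta=1,2,4,\dots$. Tabulate $P_\theta$ by Corollary 5, and compute the tables of the dirty paths inside $H$ bottom-up. For the base, also compute the table of $\pi$ up to time $i_W$. Stop as soon as some cut $Y_0$ satisfies
$$d_{P_\theta}(H,Y_0)\le\min\{\theta,k\}, \tag{8}$$
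and put $\theta_H=\theta$. By (T3), this is checked by scanning $O(k^2)$ cells.

Once $\theta\ge c(H)$, the restriction of $\mathcal O$ to $H$ uses only $P_\theta$ and proves (8) with $Y_0=G[\mathrm{hull}(H)]$. So $\theta_H\le2\max\{1,c(H)\}$. By (2) and (6),
$$\sum_{\text{all regions }H}\theta_H=\tilde O(k). \tag{9}$$

**Step 2: complete the branches.** Take the branches $B$ in chain order, and write $\theta=\theta_B$. Compute a *trial table* of $\pi$ up to the time when all of $B$ has been added. Before $B$, it uses $P$, which is already final there. Within $B$, it allows *all* small pairs but only the big pairs of excess at most $8\theta$.

In this computation, small pairs of $B$ are handled by jobs. For a big pair of $B$, the oracle answers yes exactly when
$$\rho_{P_\theta}(u,v)\le\min\{b,\ \delta(u,v)+8\theta\}.$$
These values are available from Step 1. The answer is correct by Lemma 1: an optimal mapping for a pair of excess at most $8\theta$ uses only pairs of excess at most $8\theta$.

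Next, execute all jobs for twigs of $B$ that the trial table funds, in both charts. They can be listed in $\tilde O(k^3)$ time from the times at which the diagonals increase. Add the pairs they cover to $P$, and recompute the tables of the dirty paths in $B$.

**Step 3: compute the final table** of $\pi$, using $P$.

At the end, read $d_P(F,G)$ from the table of the root path. If that path is clean, use (7) on the two roots. Output the value if it is at most $k$, and reject otherwise.

## 8. Correctness

Every value at most $k$ that we output is the cost of a mapping. So it suffices to show that $\mathcal O\subseteq P$. Only small pairs in regions are in question.

**Lemma 12.** *Every small pair of $\mathcal O$ in a base $W$ has excess at most $2\theta_W$.*

*Proof.* Write $\theta=\theta_W$. Let $\mu_0$ and $Y_0$ witness (8), and put $Y=G[\mathrm{hull}(W)]$. By Lemma 3, $\mu_0$ and $\mathcal O$ have an anchor $\tau$ with image $\tau'$.

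Split $W\setminus\tau$ into three parts: the nodes to the left of $\tau$, its ancestors, and the nodes to its right. Let their sizes be $w_1,w_2,w_3$. Split $Y\setminus\tau'$ and $Y_0\setminus\tau'$ in the same way, with sizes $y_a$ and $y^0_a$. Both mappings respect these parts. In particular, $\sum_a|y^0_a-w_a|\le\theta$.

Since $Y$ and $Y_0$ are cuts, their corresponding parts are nested. Therefore
$$d(W,Y)\le\theta+|Y\triangle Y_0|=\theta+\sum_a|y_a-y_a^0|\le2\theta+\sum_a|y_a-w_a|.$$

Let $(u,v)\in\mathcal O$ be a small pair in $W$. If $u\in\tau$, its excess is zero. Otherwise $T(u)$ lies within one part $a$, and the cost of $\mathcal O$ on that part is at least
$$\rho(u,v)+\big|(y_a-|v|)-(w_a-|u|)\big|\ge\mathrm{ex}(u,v)+|y_a-w_a|.$$
So $\mathcal O$ costs at least $\mathrm{ex}(u,v)+\sum_a|y_a-w_a|$ on $(W,Y)$. By Lemma 2 with $s=0$, this cost equals $d(W,Y)$. The claim follows. ∎

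**Lemma 13.** *Let $B$ be a branch and $\theta=\theta_B$. Every mapping has at most $\theta$ big pairs in $B$ of excess greater than $8\theta$.*

*Proof.* Let $\mu_0$ witness (8). It leaves at most $\theta$ nodes of $B$ unmatched. It suffices to bound the excess of a big pair $(u,v)$ when $\mu_0$ matches $u$ to some $u'$. As before, $u'$ and $v$ are nested.

If $v$ is $u'$ or an ancestor of it, combine $(u,v)$ with $\mu_0$ on the proper descendants of $u$. The loss on $T(u)$ is at most $2\theta+1$.

Otherwise, combine $(u,v)$ with the pairs of $\mu_0$ whose $G$-node is a proper descendant of $v$. Since $T(v)\subseteq Y_0$, the loss on $T(v)$ is at most $2\theta+1$.

In both cases $\mathrm{ex}(u,v)\le2\theta+1\le8\theta$. ∎

**Lemma 14.** $\mathcal O\subseteq P$.

*Proof.* Bases are handled by Lemma 12. For branches, we use induction in processing order. Let $(u,v)\in\mathcal O$ be a small pair in a branch $B$ with $\mathrm{ex}(u,v)>8\theta$, where $\theta=\theta_B$. We show that a job funded by the trial table covers it.

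Below any of its pairs, $\mathcal O$ attains $\rho$. By Lemmas 1 and 9, we may therefore assume that no small proper ancestor of $u$ is matched. Every matched proper ancestor of $u$ in $B$ is then big and has excess greater than $8\theta$. By Lemma 13, there are at most $\theta$ of them.

Let $u=x_i$ and $Y=G[\mathrm{hull}(X_i)]$. By (T3), $Y$ is a chart set, and $v$ is outermost in its class $j$. So
$$(X_i,\,Y)\qquad\text{and}\qquad(X_i\setminus T(u),\ Y\setminus T(v))$$
are cells of one chart. The first has $j$-coordinate $\mathrm{off}(u,v)$. Their diagonals differ only in that coordinate, by $\delta=\delta(u,v)$.

Let $q$ and $q'$ be the costs of $\mathcal O$ on these cells, so that $q-q'=\rho(u,v)$. We compare them with the trial values.

- The only nodes outside $X_i$ with a parenthesis in its span are the proper ancestors of $u$ in $B$. By Lemma 2, the first trial value is at least $q-2\theta$.
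- By induction, the pairs of $\mathcal O$ before $B$ are allowed. By Lemma 13, the trial table forbids at most $\theta$ of its pairs in $B$. So the second trial value is at most $q'+2\theta$.

The difference of the two values is at least
$$\rho(u,v)-4\theta\ \ge\ \delta+\tfrac12\mathrm{ex}(u,v)\ \ge\ \delta+\tfrac14(\mathrm{ex}(u,v)+1).$$
By Lemma 10, $\mathrm{job}(u,v,\rho(u,v))$ is funded. It covers $(u,v)$. ∎

## 9. Running time

A second use of anchors shows that a final table grows little after the base.

**Lemma 15.** *Let $\pi$ be a rich dirty path with top $t$, and put $c=c(T(t))$. In both charts, its final table satisfies $D(N,\sigma)-D(i_W,\sigma)\le3c$ for every $\sigma$.*

*Proof.* We argue in chart R; the other chart is symmetric. Let $Y_W$ and $Y_N$ be the smallest chart sets containing the $\mathcal O$-partners of $W$ and of $X_N$. Let $\sigma^W$ and $\sigma^N$ be their diagonals at times $i_W$ and $N$.

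By (T3), every node of $Y_W$ has a parenthesis in $\mathrm{hull}(W)$, and likewise for $Y_N$ and $X_N$. So $\mathcal O$ costs at most $c$ on each of $(W,Y_W)$ and $(X_N,Y_N)$.

Moreover, $\mathcal O$ maps $X_N\setminus W$ into $Y_N\setminus Y_W$. It preserves classes there and leaves at most $c$ nodes of these sets unmatched. Hence $\|\sigma^N-\sigma^W\|\le c$. Since $\mathcal O\subseteq P$, Lemma 6 gives
$$D(N,\sigma)\le2c+\|\sigma-\sigma^W\|. \tag{10}$$

If $D(i_W,\sigma)=k+1$, there is nothing to prove. Otherwise let $Y$ be the set of this cell, after clamping, and let $\mu$ attain $d_P(W,Y)$. By Lemma 3, $\mu$ and $\mathcal O$ have an anchor $\tau\subseteq W$ outside the core. Let $\tau'$ be its image.

Let part 1 of $W$ consist of the nodes to the left of $\tau$ and the ancestors of $\tau$ of left type. Let part 2 be the rest. Split $G$ in the same way around $\tau'$. The ancestors of $\tau$ are outside the core, so by (T2) both mappings respect the two parts.

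Both $Y$ and $Y_W$ contain $\tau'$. A class-1 node of $Y\triangle Y_W$ has left type and opens before $\tau'$, so it lies in part 1. A class-2 node of $Y\triangle Y_W$ is not of left type and closes after $\tau'$, so it lies in part 2.

Thus the $j$th coordinates of $Y$ and $Y_W$ differ by exactly the difference of the sizes of their $j$th parts. Comparing both with the parts of $W$ gives $|Y\triangle Y_W|\le d_P(W,Y)+c$. Adding the clamping penalty, we obtain
$$\|\sigma-\sigma^W\|\le D(i_W,\sigma)+c.$$
Together with (10), this proves the lemma. ∎

We can now add up the work.

**Preprocessing.** Each node lies below $O(\log n)$ path tops. So preprocessing all paths takes $\tilde O(n)$ time.

**Tables.** We compute $O(\log(2k))$ tables per dirty path and one trial table per branch. By (6) and Proposition 8, these take $\tilde O(k^4)$ time, excluding jobs.

**Step 1.** Every region has $\kappa=O(k^2)$. By (9), the applications of Corollary 5 take time $\tilde O(n+k^3\sum_H\theta_H)=\tilde O(n+k^4)$.

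**Jobs outside regions.** Fix a rich dirty path with top $t$. Its trial tables agree with its final table before their respective branches. So by Corollary 11, every job requested for a twig outside the regions is funded by the final table. All such twigs come after the base, and only $O(k^2)$ diagonals grow. By (5) and Lemma 15, these jobs take $\tilde O(k^3c(T(t)))$ time.

**Jobs in branches.** Let $B=X_{i_2}\setminus X_{i_1}$ be a branch of this path, with trial table $D'$. Every job executed for $B$ is funded by $D'$. We have $D'(i_1,\sigma)=D(i_1,\sigma)$. By Lemma 13, any $P$-mapping of $X_{i_2}$ becomes allowed in the trial table after deleting at most $\theta_B$ pairs. Therefore
$$D'(i_2,\sigma)-D'(i_1,\sigma)\le D(i_2,\sigma)-D(i_1,\sigma)+2\theta_B.$$
The branches occupy disjoint time intervals after the base. By (5) and Lemma 15, their jobs take $\tilde O\big(k^3(c(T(t))+\sum_B\theta_B)\big)$ time.

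Summing over all paths with (6) and (9), the jobs take $\tilde O(k^4)$ time.

So if $\mathrm{ted}(F,G)\le k$, the algorithm finds the distance within $\tilde O(n+k^4)$ time. We stop and reject if it exceeds this bound. If $\mathrm{ted}(F,G)>k$, it cannot output a value at most $k$, because that value would be the cost of a mapping. This proves the theorem. ∎
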